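\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vep}{\varepsilon}
\newcommand{\lie}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\Ly}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\Nij}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\Ro}{\mathring R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
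\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Sharp criteria for Einstein attractors]{Sharp criteria for negative Einstein spaces to be attractors for the Einstein flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ga$ be a complete negative Einstein metric of bounded geometry in dimension $n\geq4$, compact or not, and let $L$ be its Einstein operator. We prove that small vacuum perturbations of the Lorentz cone over $\ga$ decay like a power of proper time if and only if $L\geq0$, zero is not an accumulation point of the spectrum, and $\ker L$ is integrable. We also find the optimal power. Negative spectrum implies nonlinear instability. When $L$ is Fredholm, as on closed and Poincar\'e--Einstein manifolds, we settle the stability problem without assuming integrability: the cone is stable if $\ga$ locally minimizes the renormalized volume among metrics of the same scalar curvature, and it is unstable otherwise. Finally, we show that every closed negative K\"ahler--Einstein metric has this minimizing property.
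\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $(M,\ga)$ be a complete connected Riemannian manifold of dimension $n\geq4$ with $\Ric_\ga=-(n-1)\ga$. The Lorentz cone $-dt^2+t^2\ga$ solves the vacuum Einstein equations. After the spatial metric is divided by $t^2$, it becomes a fixed point of the Einstein flow. We ask for which $\ga$ the solutions starting near this fixed point stay near it and converge.

For closed $M$, Andersson and Moncrief \cite{AM} proved future stability when the Einstein operator is nonnegative and its kernel is tangent to a smooth moduli space. For noncompact $M$, Wang and Yuan \cite{WY} treated the open Milne model in dimension three. Wang \cite{Wang} then treated $n\geq4$ under a sign condition on the Weyl tensor of $\ga$, and obtained the decay rate $t^{-1+\delta}$ in Gaussian normal coordinates.

These are sufficient conditions, and both are restrictive. The sign condition forces $\ga$ to be hyperbolic (Remark \ref{rk-Weyl}). The moduli space of a negative K\"ahler--Einstein metric can be obstructed \cite{Krishna}. In this paper we give conditions that are necessary and sufficient, in the gauge and in the norms of \cite{Wang}.

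\subsection{Main results}
Throughout, $\ga$ has bounded curvature and positive injectivity radius, and $M$ may be closed. We fix an integer $N>\frac n2$. The connection $\n$, the $L^2$ product $\langle\cdot,\cdot\rangle$ and the $H^j$ norm $\|\cdot\|_j$ are those of $\ga$, and $H^\infty=\bigcap_jH^j$. Set
\[
E(g)=\Ric_g+(n-1)g,\qquad L=\n^*\n-2\Ro,\qquad (\Ro v)_{ij}=R[\ga]_{ikjl}v^{kl}.
\]
The Einstein operator $L$ is self-adjoint on symmetric $2$-tensors in $L^2$, with domain $H^2$.

We write spacetime metrics in the Gaussian form $-dt^2+t^2g$, and scale the initial time to $t=1$. Put $\tau=\ln t$, let a prime denote $\p_\tau$, and define
\[
h=g-\ga,\qquad u=\tfrac12g',\qquad a=\tr_gu .
\]
The rescaled second fundamental form is $-(g+u)$. A \emph{data set} is a solution $(g_0,u_0)$ of the vacuum constraints with $g_0-\ga,\ u_0\in H^\infty$. Its \emph{size} is
\[
\vep=\|g_0-\ga\|_{N+2}+\|u_0\|_{N+1}+\|\tr_{g_0}u_0\|_{N+2}.
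\]
No bound on higher norms is assumed, and the stability results extend to data for which only $\vep$ is finite (Remark \ref{rk-rough}). We measure decay by
\[
\D=\|u\|_{N+1}+\|u'\|_N+\|a\|_{N+2}.
\]
This quantity also controls $\|E(g)\|_N$.

The renormalized Einstein--Hilbert action of a metric $g\in\ga+H^{N+2}$ is
\begin{equation}\label{def-P}
P(g)=\int_0^1\!\!\int_M\big(G(g_s),h\big)_{g_s}\,dV_{g_s}\,ds,\qquad g_s=\ga+sh,
\end{equation}
where $G(g)=E(g)-\frac12(\tr_gE(g))g$. If $M$ is closed, then
\begin{equation}\label{P-closed}
P(g)=2(n-1)\big(\Vol(g)-\Vol(\ga)\big)-\int_M\big(R_g+n(n-1)\big)dV_g .
\end{equation}
So on metrics with $R_g=-n(n-1)$, the action is a renormalized volume.

\begin{definition}
The cone over $\ga$ is \emph{stable} if for every $\eta>0$, all data sets of sufficiently small size have a development defined for all $t\geq1$ such that $\|h\|_{N+2}\leq\eta$, $\D\to0$, and $g(t)$ converges in $H^{N+2}$ to a metric $g_\infty$ with $E(g_\infty)=0$. It is \emph{stable with rate} $\beta>0$ if in addition, for small $\vep$,
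\begin{equation}\label{rate}
\D+\|g(t)-g_\infty\|_{N+2}\leq C\vep\,t^{-\beta}.
\end{equation}
It is \emph{unstable} if there are $c_0>0$ and data sets of arbitrarily small size whose developments reach a slice with $P(g(t))\leq-c_0$.
\end{definition}

Since $P$ is continuous and $P(\ga)=0$, an unstable cone is not stable. The global developments constructed below are future causally geodesically complete.

\begin{definition}
The metric $\ga$ is \emph{integrable} if each $\ka\in\ker L$ is an $H^{N+2}$ limit of tensors $(g_j-\ga)/s_j$ with $E(g_j)=0$ and $s_j\downarrow0$.
\end{definition}

This holds trivially if $\ker L=0$. In the presence of a spectral gap it is equivalent to the usual notion, by Proposition \ref{prop-LS}. For real $\beta$ put
\[
\lambda_\beta=\beta(n-1-\beta).
\]
This is an increasing function of $\beta<\frac{n-1}2$.

\begin{theorem}\label{thm-rate}
\begin{enumerate}
\item[(i)] Let $0<\beta\leq1$. Suppose that $\spec L\subset[\lambda_\beta,\infty)$, or that $\spec L\subset\{0\}\cup(\lambda_\beta,\infty)$ and $\ga$ is integrable. Then the cone is stable with rate $\beta$. If $\ker L=0$, then $g_\infty$ is isometric to $\ga$.
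\item[(ii)] Suppose the cone is stable with rate $\beta>0$. Then $\beta\leq1$, $\spec L\subset\{0\}\cup[\lambda_\beta,\infty)$, and $\ga$ is integrable.
\end{enumerate}
In particular, the cone is stable with some rate if and only if $L\geq0$, zero is not an accumulation point of $\spec L$, and $\ga$ is integrable.
\end{theorem}

The kernel may have infinite dimension here. The next theorem deals with the cases in which there is no power rate.

\begin{theorem}\label{thm-dich}
\begin{enumerate}
\item[(i)] If $\inf\spec L<0$, the cone is unstable.
\item[(ii)] Suppose $L:H^2\to L^2$ is Fredholm. The following are equivalent.
\begin{enumerate}
\item[(a)] The cone is stable.
\item[(b)] $P(g)\geq0$ for all $g\in\ga+H^\infty$ which have $R_g=-n(n-1)$ and are sufficiently close to $\ga$ in $H^{N+2}$.
\item[(c)] $L\geq0$, and $P(g)\geq-C\|E(g)\|_N^2$ in an $H^{N+2}$ neighbourhood of $\ga$.
\end{enumerate}
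If they hold, there is $\alpha>0$ such that small data satisfy
\[
\D+\|g(t)-g_\infty\|_{N+2}\leq C(1+\ln t)^{-\alpha}.
\]
If they fail, the cone is unstable.
\end{enumerate}
\end{theorem}

The Fredholm property holds on all closed manifolds and on all Poincar\'e--Einstein manifolds \cite{Lee}. On a closed manifold, (b) says that $\ga$ is a local maximum of the Yamabe functional.

\begin{theorem}\label{thm-KE}
Let $(M,\ga)$ be any closed negative K\"ahler--Einstein manifold. Then conditions \textup{(a)--(c)} hold. Moreover, every metric $g$ close to $\ga$ in $H^{N+2}$ with $E(g)=0$ is K\"ahler. In particular, so is $g_\infty$.
\end{theorem}

Krishna \cite{Krishna} constructs a negative K\"ahler--Einstein threefold which is not integrable. By Theorems \ref{thm-rate} and \ref{thm-KE}, its cone is stable, but is not stable with any rate $\beta>0$.

\begin{corollary}\label{cor-neg}
If the sectional curvature of $\ga$ is at most $-c<0$, the cone is stable with the rate $\beta\in(0,1]$ given by $\lambda_\beta=(n-2)c$, and $g_\infty$ is isometric to $\ga$. For hyperbolic $\ga$ the rate is $\beta=1$.
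\end{corollary}

Indeed, the Bochner formula and the curvature estimate in \cite[12.69, 12.71]{Besse} give $L\geq(n-1)-\Ro\geq(n-2)c$ on trace-free tensors, while $L\geq2(n-1)$ on pure trace tensors.

\begin{remark}\label{rk-Weyl}
The hypothesis of \cite{Wang} is that $\int_M W_{ipjq}A^{ij}A^{pq}\,dV_\ga\leq0$ for all symmetric $A\in L^2$, where $W$ is the Weyl tensor of $\ga$. Localizing $A$ shows that this quadratic form is nonpositive at each point. Its trace on $S^2T^*M$ is a full contraction of $W$, hence zero, so the form vanishes. The choice $A=x\otimes y+y\otimes x$ gives $W(x,y,x,y)=0$, and so $W=0$. The main theorem of \cite{Wang} therefore concerns hyperbolic metrics. For these, Corollary \ref{cor-neg} improves $t^{-1+\delta}$ to the optimal $t^{-1}$ and identifies the limit.
\end{remark}

\begin{remark}
Two cases are not decided here. If $\inf\spec L=0$ belongs to the essential spectrum and the criterion of Theorem \ref{thm-rate} fails, there is no power rate, but we do not know when the cone is stable without a rate. If $\ker L\neq0$, we find the supremum of the rates but do not always decide whether it is attained. Note also that the bound $\beta\leq1$ is a property of the Gaussian foliation. It comes from the freedom to translate $t$.
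\end{remark}

\subsection{Related works}
Theorem \ref{thm-dich}(ii) is the analogue for the Einstein flow of dichotomies for the Ricci flow due to Haslhofer--M\"uller \cite{HM}, Kr\"oncke \cite{Kr} and Kr\"oncke--Yudowitz \cite{KY}. Up to sign, $P$ is the renormalized action of Dahl, Kr\"oncke and McCormick \cite{DKM}. Our monotone quantity is a version, in Gaussian time, of the reduced Hamiltonian of Fischer--Moncrief \cite{FM}; see \cite{DKM2} for the noncompact case.

Dai, Wang and Wei \cite{DWW} proved that a closed negative K\"ahler--Einstein metric is a local maximum of the Yamabe functional, and that nearby Einstein metrics are K\"ahler, provided all its infinitesimal complex deformations are integrable. The second statement goes back to Koiso \cite{Koiso}. Theorem \ref{thm-KE} removes this proviso. For complex surfaces the maximality follows from Seiberg--Witten theory \cite{LeBrun}. In general dimension, Nagy \cite{Nagy} related Einstein and complex deformations to third order.

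\subsection{Comments on the proof}
We do not use the Bianchi system for the Weyl tensor. Instead we work with the damped wave equation for $u$. The loss of a derivative in Gaussian coordinates is repaired by the renormalization of Fournodavlos--Luk \cite{FL}, as in \cite{WY,Wang}. The damping then reduces every norm to the $L^2$ norm of the part of $u$ in a bounded spectral subspace of $L$. This part is transverse and trace-free, so it does not see the gauge terms. Theorem \ref{thm-rate} follows from this reduction, and so does Theorem \ref{thm-dich}(i), by the scheme of Guo--Strauss \cite{GS}.

For Theorem \ref{thm-dich}(ii) we add the wave energy to the reduced Hamiltonian. The sum decreases at the rate $\D^2$, so the \L ojasiewicz method of Simon \cite{Simon} and Haraux--Jendoubi \cite{HJ} applies.

For Theorem \ref{thm-KE} we represent the kernel of $L$ by almost K\"ahler metrics. On these, Blair's formula makes $P$ comparable to the square of the norm of the Nijenhuis tensor. We choose them so that $E$ is much smaller than that norm. The gauge used for this resembles that of the symplectic curvature flow \cite{ST}.

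\subsection{Outline of the paper}
Section \ref{sec-prelim} contains the linear theory and the main equations. Section \ref{sec-near} studies $E$ and $P$ near $\ga$. The energy estimates are proved in Section \ref{sec-energy}, Theorems \ref{thm-rate} and \ref{thm-dich} in Section \ref{sec-proofs}, and Theorem \ref{thm-KE} in Section \ref{sec-KE}. Local existence is discussed in the appendix.

\section{Preliminaries}\label{sec-prelim}

\subsection{Conventions}
We write $x\lesssim y$ for $x\leq Cy$, and $x\sim y$ for $x\lesssim y\lesssim x$. Constants may depend on $(M,\ga)$, on $N$ and on a fixed rate, but not on the solution or on the small parameter $\eta$ used below. The symbol $O_j(x)$ denotes a tensor whose $H^j$ norm is $\lesssim x$. The symbol $*$ denotes a contraction whose coefficients are smooth functions of $h$ and may involve the curvature of $\ga$.

Since $\ga$ is Einstein, all derivatives of its curvature are bounded. The usual Sobolev calculus therefore holds: $C_c^\infty$ is dense in $H^j$, the space $H^N\subset L^\infty$ is an algebra, and the interpolation, Moser and elliptic estimates are valid. In particular, if $\|h\|_{N+2}$ is small, then $\Box=g^{ij}\n_i\n_j$ satisfies
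\begin{equation}\label{elliptic}
\|v\|_{N+2}\lesssim\|\Box v\|_N+\|v\|_0 .
\end{equation}
Near $h=0$ in $H^{N+2}$, the maps $E$ (with values in $H^N$) and $P$ are given by convergent power series, so they are real analytic. We have
\begin{equation}\label{dP}
dP_g(v)=\int_M(G(g),v)_g\,dV_g .
\end{equation}
For compactly supported $h$ and $v$ this is the first variation of the Einstein--Hilbert action, and the general case follows by density.

\subsection{The Einstein operator}
Let $\Pi$ be the orthogonal projection onto $K=\ker L$, and let $\Pi_*$ be the spectral projection of $L$ for $(-\infty,2n-3]$. Since $L$ is elliptic and bounded below, the range of $\Pi_*$ lies in $H^\infty$, and all Sobolev norms are equivalent on it. We write $|\ka|=\|\ka\|_0$ for $\ka\in K$.

\begin{lemma}\label{lem-TT}
Every tensor in the range of $\Pi_*$ is trace-free and divergence-free. Hence $\Pi_*(\n^2a)=\Pi_*(a\ga)=0$ for all $a\in H^2$.
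\end{lemma}

\begin{proof}
Let $T$ be $\tr$ or $\dive$. On an Einstein manifold these commute with the Lichnerowicz Laplacian $L-2(n-1)$. Thus $TL=BT$, where $B$ is the Hodge Laplacian plus $2(n-1)$, so that $B\geq2n-2$. Let $\ell<2n-3$ be a lower bound for $L$, and let $v=\Pi_*v$. For every $j$,
\[
(2n-2-\ell)^j\|Tv\|_0\leq\|T(L-\ell)^jv\|_0\leq C(2n-3-\ell)^j\|v\|_0 ,
\]
with $C$ independent of $j$. Let $j\to\infty$.
\end{proof}

Define
\[
S_\tau(\lambda)=e^{-\frac{n-1}2\tau}\,\frac{\sinh\omega\tau}{\omega},\qquad \omega^2=\tfrac{(n-1)^2}4-\lambda .
\]

\begin{lemma}\label{lem-lin}
Let $\beta<\frac{n-1}2$. Suppose $y''+(n-1)y'+Ly=F$ in a spectral subspace on which $L\geq\lambda_\beta$. Then for $\tau\geq\tau_0$,
\[
\|y(\tau)\|_0\lesssim e^{-\beta(\tau-\tau_0)}\big(\|y(\tau_0)\|_0+\|y'(\tau_0)\|_0\big)+\int_{\tau_0}^\tau e^{-\beta(\tau-r)}\|F(r)\|_0\,dr .
\]
\end{lemma}

\begin{proof}
We may take $\tau_0=0$. Then
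\[
y=\big(S_\tau'+(n-1)S_\tau\big)(L)\,y(0)+S_\tau(L)\,y'(0)+\int_0^\tau S_{\tau-r}(L)F(r)\,dr .
\]
For $\lambda\geq\lambda_\beta$ we have $\omega^2\leq\omega_0^2$, where $\omega_0=\frac{n-1}2-\beta>0$. Hence $|\cosh\omega\tau|\leq\cosh\omega_0\tau$ and $|\omega^{-1}\sinh\omega\tau|\leq\omega_0^{-1}\sinh\omega_0\tau$. So $|S_\tau|+|S'_\tau|\lesssim e^{-\beta\tau}$.
\end{proof}

\subsection{The main equations}
In Gaussian coordinates the vacuum equations consist of $g'=2u$, the evolution equation
\begin{equation}\label{eq-u}
u'+(n-1)u+ag+E=2u\circ u-au,
\end{equation}
and the constraints
\begin{equation}\label{constraints}
\tr_gE=-2(n-1)a-a^2+|u|_g^2,\qquad \dive_gu=da .
\end{equation}
Here $E=E(g)$ and $(u\circ v)_{ij}=u_{ik}g^{kl}v_{lj}$. The trace of \eqref{eq-u} gives the Raychaudhuri equation
\begin{equation}\label{eq-a}
a'+a=-|u|_g^2 .
\end{equation}
While $\|h\|_{N+2}+\D$ is small, \eqref{eq-u} shows that $\|E\|_N\lesssim\D$. It also shows that $\D(0)\lesssim\vep$.

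The variation formula for the Ricci tensor and the constraint $\dive_gu=da$ give
\[
E'=L_gu+\n^gda+E\circ u+u\circ E,
\]
where $L_g$ is the Einstein operator of $g$. We differentiate \eqref{eq-u}, insert this formula and \eqref{eq-a}, and expand $\n^g$ about $\n$. The result is
\begin{equation}\label{wave}
u''+(n-1)u'-\Box u=2\Ro u-\n^2a+a\ga+Q,
\end{equation}
where, listing the possible factors in brackets,
\[
Q=(h,\n h,\n^2h,u,u')*(u,\n u,\n a)+(\n h*\n h,\ u*u)*u .
\]
With $Q_0=Q+(g^{ij}-\ga^{ij})\n_i\n_ju$, this becomes
\begin{equation}\label{wave0}
u''+(n-1)u'+Lu=-\n^2a+a\ga+Q_0 .
\end{equation}
Since $H^N$ is an algebra,
\begin{equation}\label{est-Q}
\|Q\|_N+\|Q_0\|_0\lesssim(\|h\|_{N+2}+\D)\,\D .
\end{equation}
By Lemma \ref{lem-TT},
\begin{equation}\label{wave*}
(\Pi_*u)''+(n-1)(\Pi_*u)'+L\Pi_*u=\Pi_*Q_0 .
\end{equation}

\subsection{Construction of data}
Given small $(h,v,a)\in H^{N+2}\times H^{N+1}\times H^{N+2}$, a function $\phi$ and a vector field $\xi$, put
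\[
g=e^{2\phi}(\ga+h),\qquad u=(v+\lie_\xi\ga)^\circ+\tfrac an g,
\]
where $\circ$ denotes the $g$-trace-free part.

\begin{lemma}\label{lem-data}
There is a unique small pair $(\phi,\xi)\in H^{N+2}$ for which $(g,u)$ solves \eqref{constraints}. It depends smoothly on $(h,v,a)$. Its norm is $\lesssim$ the $H^N$ norm of the error in \eqref{constraints} at $\phi=0$, $\xi=0$. It lies in $H^\infty$ if $(h,v,a)$ does. If $v=0$ and $a=0$, then $\xi=0$ and $R_g=-n(n-1)$.
\end{lemma}

\begin{proof}
At the origin, the derivative of the constraints in $(\phi,\xi)$ is diagonal, with entries
\[
2(n-1)(\n^*\n+n),\qquad -(\n^*\n+n-1)+(1-\tfrac2n)\,d\dive .
\]
Both are elliptic, and they are coercive up to sign, so they are isomorphisms $H^{N+2}\to H^N$. Apply the implicit function theorem. Elliptic regularity, applied alternately to the equations for $\phi$ and $\xi$, gives the $H^\infty$ statement. If $v=0$ and $a=0$, solve the scalar equation with $\xi=0$ and use uniqueness.
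\end{proof}

Let $\ka=\Pi_*\ka$ with $\|\ka\|_0=1$, and take $(h,v,a)=(s\ka,0,0)$. The linearized scalar curvature vanishes on $\ka$, and the linearization of $E$ on $\ka$ is $\frac12L\ka$. We obtain data sets with
\begin{equation}\label{test}
g_0=\ga+s\ka+O_{N+2}(s^2),\qquad u_0=0,\qquad u'(0)=-\tfrac s2L\ka+O_N(s^2),
\end{equation}
uniformly in $\ka$.

\section{The action near the background metric}\label{sec-near}

Define the DeTurck field and operator by
\[
V(g)^k=g^{ij}\big(\Gamma[g]-\Gamma[\ga]\big)^k_{ij},\qquad \F(g)=E(g)-\tfrac12\lie_{V(g)}g .
\]
Then $dV_\ga(v)=\dive v-\frac12d\tr v$ and $d\F_\ga=\frac12L$. In this section $g$ lies in a small neighbourhood $\U$ of $\ga$ in $\ga+H^{N+2}$.

The operator $\dive_g-\frac12d\tr_g$ annihilates $E(g)$. It sends $\lie_Yg$ to $\Delta_gY+\Ric_g(Y)$, which is a small perturbation of $-(\n^*\n+n-1)Y$. Hence every vector field $Y\in H^{N+1}$ satisfies
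\begin{equation}\label{Bianchi}
\|Y\|_{N+1}+\|E(g)\|_N\lesssim\|E(g)-\tfrac12\lie_Yg\|_N .
\end{equation}

\begin{lemma}\label{lem-gauge}
There is a vector field $X\in H^{N+3}$, depending smoothly on $g\in\U$, such that $\Phi=\exp_\ga X$ is a diffeomorphism and $\hat g=\Phi_*g$ satisfies $V(\hat g)=0$ and $P(\hat g)=P(g)$. The maps $\Phi_*$ and $\Phi^*$ are uniformly bounded on $H^j$ for $j\leq N+2$. Moreover,
\begin{gather*}
\|X\|_{N+3}\lesssim\|V(g)\|_{N+1},\qquad \|\hat g-\ga\|_{N+2}\lesssim\|h\|_{N+2},\\
\|\hat g-g\|_0\lesssim\|X\|_{N+3},\qquad \|\Phi_*T-T\|_0\lesssim\|X\|_{N+3}\|T\|_1
\end{gather*}
for every tensor $T\in H^1$.
\end{lemma}

\begin{proof}
The condition $V(\hat g)=0$ says that $\Phi:(M,g)\to(M,\ga)$ is harmonic. Transport the tension field of $\exp_\ga X$ back to the base point along the geodesic. This defines a smooth map of $(h,X)\in H^{N+2}\times H^{N+3}$ into $H^{N+1}$. It equals $-V(g)$ at $X=0$. Its derivative in $X$ at the origin is the isomorphism $-(\n^*\n+n-1)$. The implicit function theorem gives $X$ and the first estimate.

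The map $\Phi$ is uniformly $C^1$ close to the identity, so it is a diffeomorphism. The bounds in $H^j$, and the continuity of $(X,g)\mapsto\Phi^*g$, are the standard composition properties of Sobolev diffeomorphisms \cite{Ebin}, applied in a uniform atlas. The two $L^2$ estimates follow by integrating along the path $\exp_\ga(sX)$. Along the same path $P$ is constant, by \eqref{dP} and $\dive_gG(g)=0$, when $X$ and the metric perturbation are in $C_c^\infty$. Density gives $P(\hat g)=P(g)$ in general.
\end{proof}

Now suppose that zero is not an accumulation point of $\spec L$. Then $L:H^{N+2}\cap K^\perp\to H^N\cap K^\perp$ is an isomorphism. The analytic implicit function theorem gives an analytic map $\sigma(\ka)=\ga+\ka+O_{N+2}(|\ka|^2)$, defined for small $\ka\in K$, with
\[
\Pi(\sigma(\ka)-\ga)=\ka,\qquad(1-\Pi)\F(\sigma(\ka))=0 .
\]
Put $f(\ka)=P(\sigma(\ka))$ and $\ka(g)=\Pi(\hat g-\ga)$.

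\begin{proposition}\label{prop-LS}
For $g\in\U$,
\begin{equation}\label{LS}
\|\hat g-\sigma(\ka(g))\|_{N+2}\lesssim\|E(g)\|_N,\qquad|P(g)-f(\ka(g))|\lesssim\|E(g)\|_N^2 .
\end{equation}
If $\ga$ is integrable, then $E(\sigma(\ka))=0$ for all small $\ka$, and
\begin{equation}\label{PiE}
\|\Pi E(g)\|_0\lesssim\|h\|_{N+2}\|E(g)\|_N .
\end{equation}
If $\dim K<\infty$, there is $\theta\in(0,\frac12)$ such that
\begin{equation}\label{Loj}
|P(g)|^{1-\theta}\lesssim\|E(g)\|_N .
\end{equation}
\end{proposition}

\begin{proof}
Let $\ka=\ka(g)$ and $w=\hat g-\sigma(\ka)\in K^\perp$. Since $V(\hat g)=0$,
\begin{equation}\label{expand}
E(\hat g)=\F(\hat g)=\F(\sigma(\ka))+\tfrac12Lw+O_N(\|h\|_{N+2}\|w\|_{N+2}).
\end{equation}
Applying $1-\Pi$ gives $\|w\|_{N+2}\lesssim\|E(\hat g)\|_N\lesssim\|E(g)\|_N$. It follows that $\|E\|_N\lesssim\|E(g)\|_N$ on the whole segment from $\sigma(\ka)$ to $\hat g$. By \eqref{dP} we obtain \eqref{LS}, and also $|df(\ka)|\lesssim\|E(g)\|_N$.

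If $\dim K<\infty$, the \L ojasiewicz inequality \cite{Loj} for the analytic function $f$ with $f(0)=0$ states that $|f|^{1-\theta}\lesssim|df|$ near $0$ for some $\theta>0$. We may decrease $\theta$. Together with \eqref{LS}, this gives \eqref{Loj}.

Suppose $\ga$ is integrable. Fix $\ka\in K$, and take $g_j$, $s_j$ as in the definition. By \eqref{LS}, $\hat g_j=\sigma(\ka_j)$ with $\ka_j=\ka(g_j)$. So $\ka_j$ is a zero of the analytic map $\F\circ\sigma$. By Lemma \ref{lem-TT}, $V(g_j)=o(s_j)$ in $H^{N+1}$, and Lemma \ref{lem-gauge} then gives $\ka_j/s_j\to\ka$. Hence the lowest nonzero homogeneous term of $\F\circ\sigma$, if there were one, would vanish at $\ka$. Since $\ka$ is arbitrary, $\F\circ\sigma=0$. By \eqref{Bianchi}, $E\circ\sigma=0$.

Finally, applying $\Pi$ to \eqref{expand} gives \eqref{PiE} with $E(\hat g)$ on the left. By Lemma \ref{lem-gauge}, $\|E(\hat g)-E(g)\|_0\lesssim\|h\|_{N+2}\|E(g)\|_1$, which completes the proof.
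\end{proof}

\section{Energy estimates}\label{sec-energy}

We consider a development with $h$ smooth in $\tau$ with values in $H^\infty$, as provided by Proposition \ref{prop-local}. No assumption on $\spec L$ is made in this section.

\subsection{Estimates for $u$, $a$ and $h$}
Put $z=u'+\frac{n-1}2u$ and $b=\Box a+2(u,u')_g$. Define
\begin{align*}
\W&=\|u\|_0^2+\sum_{j\leq N}\int_M\Big(|\n^jz|^2+g^{kl}\big(\n_k\n^ju,\n_l\n^ju\big)_\ga\Big)dV_\ga,\\
\A&=\|a\|_N^2+\|b\|_N^2 .
\end{align*}

\begin{proposition}\label{prop-energy}
There is $\eta_0>0$ such that, on any interval where $\|h\|_{N+2}+\D\leq\eta_0$,
\begin{gather}
\D^2\sim\W+\A,\qquad\|a\|_{N+2}\lesssim\A^{1/2}+\D^2,\label{equiv}\\
\W'+\tfrac52\W\leq C\big(\|u\|_0^2+\|a\|_{N+2}^2\big),\label{est-W}\\
\A'+2\A\leq C\A^{1/2}\D^2,\label{est-A}\\
\|h(\tau)-h(\tau_0)\|_{N+2}\lesssim\D(\tau_0)+\D(\tau)+\int_{\tau_0}^\tau\D\qquad(\tau\geq\tau_0).\label{est-h}
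\end{gather}
\end{proposition}

\begin{proof}
We have $\W\sim\|u\|_{N+1}^2+\|u'\|_N^2$ and $b=\Box a+O_N(\D^2)$. So \eqref{equiv} follows from \eqref{elliptic}.

By \eqref{wave} and \eqref{est-Q},
\[
u'+\tfrac{n-1}2u=z,\qquad z'+\tfrac{n-1}2z-\Box u=O_N\big(\|u\|_N+\|a\|_{N+2}+\eta_0\D\big).
\]
For $j\leq N$, the commutator $[\n^j,\Box]u$ consists of terms $\n^i(g^{-1})*\n^{j+2-i}u$ with $1\leq i\leq j$, and of curvature terms with at most $j$ derivatives of $u$. It is therefore $O_0(\eta_0\D+\|u\|_N)$. Differentiate $\W$ and integrate by parts once. The terms $\Box\n^ju$ cancel, and derivatives falling on $g^{kl}$ contribute $O(\eta_0\W)$. Thus
\[
\W'+(n-1)\W\leq C\W^{1/2}\big(\|u\|_N+\|a\|_{N+2}+\eta_0\D\big).
\]
Use $\D\lesssim\W^{1/2}+\|a\|_{N+2}$, and interpolate $\|u\|_N$ between $\|u\|_0$ and $\|u\|_{N+1}$. Since $n-1\geq3$, this gives \eqref{est-W} for small $\eta_0$.

By \eqref{wave}, $\Box u=u''+O_N(\D)$. Applying $\Box$ to \eqref{eq-a} therefore gives
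\[
(\Box a)'+\Box a=-2(u,\Box u)_g+O_N(\D^2)=-2\big((u,u')_g\big)'+O_N(\D^2).
\]
So $b'+b=O_N(\D^2)$. Also $a'+a=O_N(\D^2)$, and \eqref{est-A} follows.

In the same way,
\[
(\Box h-2u')'=(g^{kl})'\n_k\n_lh+2(\Box u-u'')=O_N(\D).
\]
Integrate this from $\tau_0$ to $\tau$. Since $\|h(\tau)-h(\tau_0)\|_{N+1}\lesssim\int_{\tau_0}^\tau\D$, we may replace the operator $\Box$ at time $\tau_0$ by that at time $\tau$, with an error $O_N(\int_{\tau_0}^\tau\D)$. Then \eqref{elliptic} gives \eqref{est-h}.
\end{proof}

In particular $(\W+\A)'\leq C(\W+\A)$. Hence, for $\tau\geq\tau_0$,
\begin{equation}\label{crude}
\D(\tau)\lesssim e^{C(\tau-\tau_0)}\D(\tau_0),\qquad\D(\tau)\lesssim\D(\tau_0)+\int_{\tau_0}^\tau\D .
\end{equation}

\subsection{The bootstrap interval}
Let $\eta$ be much smaller than $\eta_0$, and let $\vep\leq\eta$. Let $T_\eta$ be the first time at which $\int_0^\tau\D=\eta$, with $T_\eta=\infty$ if there is none.

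\begin{lemma}\label{lem-boot}
The solution exists at every finite time $\tau\leq T_\eta$, and there
\begin{equation}\label{boot}
\|h\|_{N+2}+\D\lesssim\vep+\int_0^\tau\D\lesssim\eta .
\end{equation}
If $T_\eta=\infty$, then $\D\to0$, the metric converges in $H^{N+2}$ to some $g_\infty$ with $E(g_\infty)=0$, and
\begin{equation}\label{tail}
\|g(\tau)-g_\infty\|_{N+2}\lesssim\D(\tau)+\int_\tau^\infty\D .
\end{equation}
In this case the spacetime is future causally geodesically complete.
\end{lemma}

\begin{proof}
The bound \eqref{boot} follows from \eqref{est-h} and \eqref{crude} by a continuity argument. Existence then follows from Proposition \ref{prop-local}. If $T_\eta=\infty$, \eqref{crude} gives
\begin{equation}\label{mean}
\D(\tau)\lesssim\int_{\tau-1}^\tau\D\qquad(\tau\geq1),
\end{equation}
so $\D\to0$. Now \eqref{est-h} gives convergence and \eqref{tail}, and $\|E\|_N\lesssim\D$ gives $E(g_\infty)=0$.

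Along an affinely parametrized future causal geodesic, $\ddot t=-t\,(g+u)(\dot x,\dot x)\leq0$. So $\dot t$ is bounded, and by causality so is $|\dot x|_\ga$. As $\ga$ is complete, the geodesic extends for all positive parameter values.
\end{proof}

From now on all times are finite and at most $T_\eta$.

\subsection{Reduction to low frequencies}
On an interval $[\tau_0,\tau_1]$, write $[F]_\beta=\sup e^{\beta(\tau-\tau_0)}F(\tau)$.

\begin{lemma}\label{lem-key}
For small $\eta$, and uniformly in $\beta\in(-\infty,1]$ and in the interval,
\begin{align}
[\|a\|_{N+2}]_\beta&\lesssim\D(\tau_0)+\eta[\D]_\beta,\label{key-a}\\
[\D]_\beta&\lesssim\D(\tau_0)+[\|\Pi_*u\|_0]_\beta .\label{key}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{est-A},
\[
\A^{1/2}(\tau)\lesssim e^{-(\tau-\tau_0)}\D(\tau_0)+\int_{\tau_0}^\tau e^{-(\tau-r)}\D(r)^2\,dr .
\]
For $\beta\leq1$ we have $e^{-(\tau-r)}\D(r)\leq e^{-\beta(\tau-\tau_0)}[\D]_\beta$. Since $\int\D\leq\eta$, this and \eqref{equiv} give \eqref{key-a}.

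On the range of $1-\Pi_*$ we have $L\geq2n-3\geq\lambda_{5/4}$, and $\frac54<\frac{n-1}2$. Lemma \ref{lem-lin} with exponent $\frac54$, applied to \eqref{wave0}, yields
\begin{equation}\label{high}
[\|(1-\Pi_*)u\|_0]_\beta\lesssim\D(\tau_0)+[\|a\|_2+\|Q_0\|_0]_\beta\lesssim\D(\tau_0)+\eta[\D]_\beta .
\end{equation}
By \eqref{est-W}, $[\W^{1/2}]_\beta\lesssim\D(\tau_0)+[\|u\|_0]_\beta+[\|a\|_{N+2}]_\beta$. Add these estimates and absorb $\eta[\D]_\beta$.
\end{proof}

\subsection{A monotone quantity}
For a small constant $c_1>0$ define
\[
\Ly_0=P(g)+\int_M\big(|u|_g^2+(n-1)a^2\big)dV_g,\qquad\Ly=\Ly_0+c_1\W+\A .
\]

\begin{lemma}\label{lem-mono}
There are $c_1,c>0$ such that, for small $\eta$,
\[
\Ly_0'\leq-\|u\|_0^2,\qquad\Ly'\leq-c\D^2,\qquad0\leq\Ly-P(g)\lesssim\D^2,\qquad|\Ly(0)|\lesssim\vep^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{dP}, $P(g)'=\int_M\big(2(E,u)_g-a\tr_gE\big)dV_g$. Substitute \eqref{eq-u} for $E$ and \eqref{constraints} for $\tr_gE$. Up to terms bounded by $C\int_M|u|^3$, we obtain
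\[
\Big(P(g)+\int_M|u|_g^2\,dV_g\Big)'=\int_M\big(-2(n-1)|u|_g^2+2(n-2)a^2\big)dV_g .
\]
With the same error, \eqref{eq-a} gives $(\int_Ma^2dV_g)'=-2\int_Ma^2dV_g$. Since $\|u\|_{L^\infty}\lesssim\eta$, the first inequality follows. Proposition \ref{prop-energy} then gives
\[
\Ly'\leq-\|u\|_0^2-\tfrac52c_1\W-2\A+Cc_1\big(\|u\|_0^2+\A\big)+C\D^3 .
\]
Choose $c_1$ with $Cc_1\leq1$, and then take $\eta$ small. The last two statements follow from \eqref{equiv} and from $P(\ga)=0$, $dP_\ga=0$.
\end{proof}

\section{Stability and instability}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thm-rate}(i)}
We use Lemma \ref{lem-key} with $\tau_0=0$.

\emph{The integrable case.} Suppose that $\ga$ is integrable and $\spec L\subset\{0\}\cup(\lambda_\beta,\infty)$. The spectrum is closed, so $L\geq\lambda_{\beta'}$ on $K^\perp$ for some $\beta'\in(\beta,\frac{n-1}2)$. Lemma \ref{lem-lin} with exponent $\beta'$, applied to \eqref{wave*}, gives
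\[
[\|(\Pi_*-\Pi)u\|_0]_\beta\lesssim\vep+\eta[\D]_\beta .
\]
Next apply $\Pi$ to \eqref{eq-u}. By Lemma \ref{lem-TT} and \eqref{PiE},
\[
(\Pi u)'+(n-1)\Pi u=O_0(\eta\D).
\]
So $\Pi u$ obeys the same bound. For a fixed small $\eta$, \eqref{key} now gives $[\D]_\beta\lesssim\vep$. Thus $\int\D\lesssim\vep$, and $T_\eta=\infty$ when $\vep$ is small. Lemma \ref{lem-boot} yields \eqref{rate} and $\|h\|_{N+2}\lesssim\vep$. If $K=0$, then \eqref{LS} gives $\hat g_\infty=\ga$.

\emph{The endpoint.} Suppose $L\geq\lambda_\beta$. Then $K=0$, and the first case applies with the rate $\frac34\beta$. Let $\Phi$ be the diffeomorphism of Lemma \ref{lem-gauge} for $g_\infty$, so that $\Phi_*g_\infty=\ga$. The metrics $\tilde g=\Phi_*g$ lie in $\ga+H^{N+2}$ and solve the same geometric equations. They satisfy
\[
\|\tilde g-\ga\|_{N+2}\lesssim\|g-g_\infty\|_{N+2}\lesssim\vep e^{-3\beta\tau/4}.
\]
The norms of $\tilde u=\Phi_*u$ and $\tilde a=\Phi_*a$ are comparable to those of $u$ and $a$. Hence \eqref{wave0} holds for $\tilde u$ with $\|\tilde Q_0\|_0\lesssim\vep^2e^{-3\beta\tau/2}$.

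Lemma \ref{lem-lin} with exponent $\beta$ now gives $[\|\Pi_*\tilde u\|_0]_\beta\lesssim\vep$. As in \eqref{high}, and by \eqref{key-a}, we have $[\|(1-\Pi_*)\tilde u\|_0]_\beta\lesssim\vep+\eta[\D]_\beta$. Therefore $[\|u\|_0]_\beta\lesssim\vep+\eta[\D]_\beta$. By \eqref{key}, $[\D]_\beta\lesssim\vep$ on every finite interval, and \eqref{tail} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm-rate}(ii)}
By \eqref{rate}, all small data have $T_\eta=\infty$ and $\|h\|_{N+2}\lesssim\vep$.

Suppose $\beta>1$. By Lemma \ref{lem-data} there are data of size $O(s)$ with $a(0)=s\psi$, where $0\neq\psi\in C_c^\infty$. Since $e^\tau a\to0$, \eqref{eq-a} gives $a(0)=\int_0^\infty e^\tau|u|_g^2\,d\tau=O_0(s^2)$. This is false for small $s$, so $\beta\leq1$.

Now take the data \eqref{test}. We have $Q_0=O_0(s^2)$, so \eqref{wave*} gives, for each fixed $\tau$,
\[
\Pi_*u(\tau)=-\tfrac s2S_\tau(L)L\ka+O_0(s^2).
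\]
Divide by $s$, use \eqref{rate}, and let $s\to0$. Then $\|S_\tau(L)L\ka\|_0\lesssim e^{-\beta\tau}$ for all $\tau$.

Suppose $\spec L$ contained a nonzero number less than $\lambda_\beta$. We could then choose $\ka$ with spectral support in a compact set that avoids $0$ and lies in $(-\infty,\lambda_{\beta'}]$, for some $\beta'<\beta$. On this set $S_\tau(\lambda)\geq S_\tau(\lambda_{\beta'})\gtrsim e^{-\beta'\tau}$ for $\tau\geq1$. This contradicts the bound just proved.

Finally let $\ka\in K$ in \eqref{test}. Then $\D(0)\lesssim s^2$. By \eqref{crude} and \eqref{rate},
\[
\D(\tau)\lesssim\min\{s^2e^{C\tau},\ se^{-\beta\tau}\}.
\]
So $\int_0^\infty\D=o(s)$. By \eqref{tail}, $g_\infty=\ga+s\ka+o(s)$ in $H^{N+2}$. Hence $\ga$ is integrable. \qed

\subsection{Proof of Theorem \ref{thm-dich}(i)}
Write $\inf\spec L=\lambda_{-\mu}$ with $\mu>0$. For large $T$, choose $\ka$ with $\|\ka\|_0=1$ and spectral support in $[\lambda_{-\mu},\lambda_{-\mu}+T^{-1}]$. Then $y(\tau)=-\frac12S_\tau(L)L\ka$ satisfies, uniformly in $T$,
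\[
\|y(\tau)\|_0\lesssim e^{\mu\tau}\quad(\tau\geq0),\qquad\|y(\tau)\|_0\gtrsim e^{\mu\tau}\quad(T-1\leq\tau\leq T).
\]
Fix a small $\eta$. Take the data \eqref{test} with $s=\delta e^{-\mu T}$, where $\delta$ is small and independent of $T$.

On $[0,\tau_1]$, with $\tau_1\leq\min\{T,T_\eta\}$, put $m=s+[\D]_{-\mu}$. By \eqref{boot} and \eqref{est-Q}, $\|Q_0\|_0\lesssim m^2e^{2\mu\tau}$. Lemma \ref{lem-lin} with exponent $-\mu$ gives
\begin{equation}\label{approx}
\|\Pi_*u-sy\|_0\lesssim m^2e^{2\mu\tau}.
\end{equation}
By \eqref{key}, $m\lesssim s+m^2e^{\mu T}$. That is,
\[
m/s\leq C\big(1+\delta(m/s)^2\big).
\]
The ratio $m/s$ is continuous in $\tau_1$ and bounded at $\tau_1=0$. So $m\lesssim s$ if $\delta$ is small. Then $\int\D\lesssim\delta$, and hence $T<T_\eta$ for small $\delta$.

On $[T-1,T]$, \eqref{approx} gives $\D\geq c\delta-C\delta^2\gtrsim\delta$. By Lemma \ref{lem-mono},
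\[
P(g(T))\leq\Ly(T)\leq Cs^2-c\delta^2 .
\]
As $T\to\infty$ the size of the data tends to zero, while $\delta$ stays fixed. \qed

\subsection{Proof of Theorem \ref{thm-dich}(ii)}
Since $L$ is Fredholm, \eqref{Loj} holds. With Lemma \ref{lem-mono} it gives $|\Ly|^{1-\theta}\lesssim\D$. Put $\Theta=\sgn(\Ly)|\Ly|^\theta$. Where $\Ly\neq0$ we have $\Theta'\leq-c\D$. The zero set of the monotone function $\Ly$ is an interval, and $\D=0$ in its interior. Therefore
\begin{equation}\label{length}
c\int_{\tau_0}^{\tau}\D\leq\Theta(\tau_0)-\Theta(\tau),\qquad|\Theta(0)|\lesssim\vep^{2\theta}.
\end{equation}

\emph{If \textup{(b)} fails, the cone is unstable.} There are metrics $g_0$ arbitrarily close to $\ga$ with $R_{g_0}=-n(n-1)$ and $P(g_0)<0$. Each pair $(g_0,0)$ is a data set, and along its development
\[
P(g)\leq\Ly_0\leq\Ly_0(0)=P(g_0)<0 .
\]
Fix a small $\eta$. If $T_\eta=\infty$, then $E(g_\infty)=0$ and $P(g_\infty)<0$, contrary to \eqref{Loj}. So $T_\eta<\infty$, and \eqref{length} gives $\Theta(T_\eta)\leq C\vep^{2\theta}-c\eta$. For small $\vep$ we conclude that
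\[
P(g(T_\eta))\leq\Ly(T_\eta)\leq-(c\eta/2)^{1/\theta}.
\]
In particular, (a) implies (b).

\emph{\textup{(b)} implies \textup{(c)}.} If $L$ had negative spectrum, we could choose $\ka$ in \eqref{test} with $\langle L\ka,\ka\rangle<0$. Then $P(g_0)=\frac{s^2}4\langle L\ka,\ka\rangle+O(s^3)<0$ for small $s$, contrary to (b). So $L\geq0$.

Let $g\in\ga+H^\infty$ be close to $\ga$. Lemma \ref{lem-data} gives $\tilde g=e^{2\phi}g$ with $R_{\tilde g}=-n(n-1)$ and $\|\phi\|_{N+2}\lesssim\|E(g)\|_N$. The tensor $G(\tilde g)$ is trace-free, so $dP_{\tilde g}$ vanishes in conformal directions. Hence
\[
P(g)\geq P(\tilde g)-C\|\phi\|_{N+2}^2\geq-C\|E(g)\|_N^2 .
\]
By density this holds in an $H^{N+2}$ neighbourhood of $\ga$.

\emph{\textup{(c)} implies \textup{(a)}.} Since $L\geq0$, Lemma \ref{lem-lin} with exponent $0$ and \eqref{key} give
\[
[\D]_0\lesssim\D(\tau_0)+\eta\ell[\D]_0
\]
on any interval of length at most $\ell$. So there is $C_0$, independent of $\ell$, such that
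\begin{equation}\label{slow}
\D(\tau)\leq C_0\D(r)\qquad\text{for }0\leq\tau-r\leq\ell,
\end{equation}
provided $\eta\ell$ is small. We first fix $\ell$ large, then $\eta$ small, and then $\vep$ small.

We claim that $\Ly\geq0$ before the time $T_\eta$. If not, let $\tau_0<T_\eta$ be the infimum of the times at which $\Ly<0$. By \eqref{length} and \eqref{boot}, both $\int_0^{\tau_0}\D$ and $\D(\tau_0)$ are $O(\vep^{2\theta})$. Then \eqref{slow} shows that $\tau_1=\tau_0+\ell$ is less than $T_\eta$. We have $\Ly(\tau_0)\leq0$ and $\Ly(\tau_1)<0$. By (c), Lemma \ref{lem-mono} and \eqref{slow},
\[
C\D(\tau_1)^2\geq-P(g(\tau_1))\geq-\Ly(\tau_1)\geq c\int_{\tau_0}^{\tau_1}\D^2\geq c\,\ell\,C_0^{-2}\D(\tau_1)^2 .
\]
For $\ell>CC_0^2/c$ this forces $\D(\tau_1)=0$, and then $\Ly(\tau_1)=0$. This contradiction proves the claim.

Now \eqref{length} gives $\int_0^{T_\eta}\D\lesssim\vep^{2\theta}$. So $T_\eta=\infty$, and the cone is stable by Lemma \ref{lem-boot}. Moreover $\Ly'\leq-c\Ly^{2-2\theta}$, so $\Ly\lesssim(1+\tau)^{-1/(1-2\theta)}$. By \eqref{length},
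\[
\int_\tau^\infty\D\lesssim(1+\tau)^{-\alpha},\qquad\alpha=\frac\theta{1-2\theta}.
\]
The stated decay follows from \eqref{mean} and \eqref{tail}. \qed

\section{K\"ahler--Einstein backgrounds}\label{sec-KE}

Let $M$ be closed, and let $\ga$ be K\"ahler with complex structure $J_0$ and K\"ahler form $\Omega=\ga(J_0\cdot,\cdot)$. Let $q$ be a small symmetric $J_0$-anti-invariant tensor, regarded as an endomorphism. Then
\[
g_q=\ga(e^q\cdot,\cdot),\qquad J_q=J_0e^q
\]
satisfy $g_q(J_q\cdot,\cdot)=\Omega$. So they form an almost K\"ahler structure, with the same volume form as $\ga$. Let $\Nij_q$ be the Nijenhuis tensor of $J_q$. A superscript $+$ denotes the $J_q$-invariant part of a $2$-tensor.

\subsection{Known identities}
We use the following three facts.

\begin{enumerate}
\item[(K1)] (Koiso \cite{Koiso}; see also \cite[\S\S2--3]{DWW}.) The operator $L$ is nonnegative and preserves the $J_0$-invariant and $J_0$-anti-invariant tensors. Each $\psi\in K$ is anti-invariant and corresponds to a harmonic $(0,1)$-form with values in $T^{1,0}M$. In particular, the derivative of $q\mapsto\Nij_q$ at $q=0$ vanishes on $K$.

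\item[(K2)] (Blair's formula; see \cite[\S2]{AD}.) The integral $\int_M(R_{g_q}+\frac14|\n^{g_q}J_q|^2)\,dV$ does not depend on $q$. The tensors $\n^{g_q}J_q$ and $\Nij_q$ determine each other algebraically, and their norms are proportional. So by \eqref{P-closed},
\begin{equation}\label{Blair}
P(g_q)=c_2\int_M|\Nij_q|_{g_q}^2\,dV_\ga,\qquad c_2>0 .
\end{equation}

\item[(K3)] (See \cite{AD}.) The Ricci form $\rho_q$ of the canonical Hermitian connection is closed and represents $2\pi c_1(M,\Omega)$. It satisfies $\rho_q^+=\Ric_{g_q}^+(J_q\cdot,\cdot)+\Nij_q*\Nij_q$.
\end{enumerate}

The last term in (K3) contains no derivative of $\Nij_q$. Indeed, $\rho_q$ differs from the $*$-Ricci form by a term quadratic in $\n J$. The $*$-Ricci form equals $\Ric^+(J\cdot,\cdot)+\frac12\n^*\n\Omega$. The invariant part of $\n^*\n\Omega$ is quadratic in $\n J$, because $J^2=-1$. In these formulas $\n$ is the connection of $g_q$.

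\subsection{Approximately Einstein almost K\"ahler metrics}

\begin{proposition}\label{prop-AK}
There is a smooth map $q(\ka)=\ka+O_{4N+2}(|\ka|^2)$, defined for small $\ka\in K$, such that $q=q(\ka)$ satisfies
\[
\|E(g_q)\|_N\lesssim|\ka|^{1/2}\|\Nij_q\|_0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. The gauge.} By (K3), the form $\zeta_q=\rho_q+(n-1)\Omega$ is exact, and
\[
\zeta_q^+=E(g_q)^+(J_q\cdot,\cdot)+\Nij_q*\Nij_q .
\]
For any vector field $Y$ we have
\[
d\iota_Y\Omega=\lie_Y\Omega=(\lie_Yg_q)(J_q\cdot,\cdot)+g_q\big((\lie_YJ_q)\cdot,\cdot\big).
\]
The last term is anti-invariant, since $\lie_YJ_q$ anticommutes with $J_q$. Hence
\begin{equation}\label{inv}
\big(\zeta_q-\tfrac12d\iota_Y\Omega\big)^+=\big(E(g_q)-\tfrac12\lie_Yg_q\big)^+(J_q\cdot,\cdot)+\Nij_q*\Nij_q .
\end{equation}

Consider the exact form $\chi_q=2\zeta_q-d\iota_{V(g_q)}\Omega$. It vanishes at $q=0$. Let $\dot\chi$ be its derivative there in a direction $\dot q$. By \eqref{inv}, the invariant part of $\dot\chi$ is $(L\dot q)^+(J_0\cdot,\cdot)$, which is zero by (K1). So $\dot\chi$ is exact and anti-invariant. For an anti-invariant form, $\dot\chi\wedge\dot\chi\wedge\Omega^{n/2-2}$ is a positive multiple of $|\dot\chi|^2dV_\ga$. Stokes' theorem gives $\dot\chi=0$.

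Define $Y_1(q)$ by letting $\iota_{Y_1}\Omega$ be the $\ga$-coexact primitive of $\chi_q$. Put
\[
Y(q)=V(g_q)+Y_1(q),\qquad\mathcal G(q)=E(g_q)-\tfrac12\lie_{Y(q)}g_q .
\]
Then $\mathcal G$ is a smooth map from $H^{4N+2}$ to $H^{4N}$. Since $dY_1(0)=0$, we have $d\mathcal G(0)=\frac12L$. Since $\zeta_q=\frac12d\iota_{Y(q)}\Omega$, the identity \eqref{inv} gives
\begin{equation}\label{Gplus}
\mathcal G(q)^+=\Nij_q*\Nij_q .
\end{equation}

\emph{Step 2. The family.} Let $p$ be the pointwise projection onto the $J_0$-anti-invariant tensors. By (K1) and the implicit function theorem, there is an anti-invariant $q(\ka)=\ka+O_{4N+2}(|\ka|^2)$ with $\Pi q=\ka$ and
\[
\psi:=p\,\mathcal G(q)\in K .
\]
Put $\nu=\|\Nij_q\|_0$, so that $\nu\lesssim|\ka|$. By interpolation,
\[
\|\Nij_q*\Nij_q\|_N\lesssim\|\Nij_q\|_N^2\lesssim\nu^{3/2}\|\Nij_q\|_{4N}^{1/2}\lesssim\nu^{3/2}.
\]
The projections onto the $J_0$-invariant and $J_q$-invariant parts differ by $O_N(|\ka|)$. So \eqref{Gplus} gives $\|(1-p)\mathcal G\|_N\lesssim\nu^{3/2}+|\ka|\|\mathcal G\|_N$. It follows that $\|\mathcal G\|_N\lesssim|\psi|+\nu^{3/2}$. By \eqref{Bianchi},
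\begin{equation}\label{EY}
\|E(g_q)\|_N+\|Y\|_{N+1}\lesssim|\psi|+\nu^{3/2}.
\end{equation}

\emph{Step 3. The obstruction $\psi$.} We have $|\psi|^2=\langle\mathcal G,\psi\rangle$. Since $\psi$ is divergence-free, $\langle\lie_Y\ga,\psi\rangle=0$. Therefore
\[
|\langle\lie_Yg_q,\psi\rangle|\lesssim|\ka|\,\|Y\|_1|\psi| .
\]
Since $\psi$ is trace-free, \eqref{dP} gives
\[
\frac d{ds}\Big|_{s=0}P(g_{q+s\psi})=\langle E(g_q),\psi\rangle+O\big(|\ka|\,\|E(g_q)\|_0|\psi|\big).
\]
By (K1), the $s$-derivative of $\Nij_{q+s\psi}$ at $s=0$ is $O_0(|\ka||\psi|)$. So \eqref{Blair} shows that the left side is $O(|\ka|\nu|\psi|)$. Combining these bounds with \eqref{EY}, we find
\[
|\psi|\lesssim|\ka|\big(\nu+|\psi|\big).
\]
Hence $|\psi|\lesssim|\ka|\nu$, and \eqref{EY} proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm-KE}}
With the notation of Section \ref{sec-near}, put $\Psi(\ka)=\ka(g_{q(\ka)})$. By \eqref{LS}, \eqref{Blair} and Proposition \ref{prop-AK}, for small $\ka$ we have
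\begin{equation}\label{fpos}
f(\Psi(\ka))\geq P(g_q)-C\|E(g_q)\|_N^2\geq c\|\Nij_q\|_0^2,\qquad q=q(\ka).
\end{equation}
By Lemma \ref{lem-TT}, $V(g_q)=O_{N+1}(|\ka|^2)$. So Lemma \ref{lem-gauge} shows that $\Psi$ is continuous and $\Psi(\ka)=\ka+O(|\ka|^2)$. Since $K$ has finite dimension, Brouwer's theorem implies that the image of $\Psi$ contains a neighbourhood of $0$. Thus $f\geq0$ near $0$.

By \eqref{LS}, $P(g)\geq-C\|E(g)\|_N^2$ near $\ga$. Also $L\geq0$ by (K1). This is condition (c), and Theorem \ref{thm-dich} gives (a) and (b).

Now let $g$ be close to $\ga$ with $E(g)=0$. Write $\ka(g)=\Psi(\ka)$ and $q=q(\ka)$. By \eqref{LS} and \eqref{Loj}, $\hat g=\sigma(\Psi(\ka))$ and $f(\Psi(\ka))=P(g)=0$. By \eqref{fpos}, $\Nij_q=0$, so $g_q$ is K\"ahler. Proposition \ref{prop-AK} gives $E(g_q)=0$. Then \eqref{LS} gives $\hat g_q=\sigma(\Psi(\ka))=\hat g$. Hence $g$ is isometric to $g_q$. \qed

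\appendix
\section{Local existence and continuation}

\begin{proposition}\label{prop-local}
Every data set of small size has a unique maximal development in Gaussian form with $h\in C^\infty([0,T_*);H^\infty)$. If $T_*<\infty$, then $\|h\|_{N+2}+\D$ exceeds $\eta_0$ somewhere on $[0,T_*)$.
\end{proposition}

\begin{proof}
In the wave map gauge relative to the cone, the vacuum equations form a quasilinear wave system for the difference of the two spacetime metrics. On compact time intervals its coefficients are bounded together with all their derivatives. The classical local theory \cite{CB} gives a solution, unique up to isometry, for which this difference is smooth in time with values in $H^\infty$. Its lifespan is bounded below in terms of finitely many Sobolev norms of the data.

The normal geodesics solve an ordinary differential equation whose coefficients differ from those of the cone by $H^\infty$ terms. So, on a shorter interval with the same kind of lower bound, the normal exponential map is a diffeomorphism onto its image which differs from the identity by an $H^\infty$ term. It puts the solution in Gaussian form.

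Suppose $T_*<\infty$ and $\|h\|_{N+2}+\D\leq\eta_0$ on $[0,T_*)$. It suffices to show that
\[
Z_m=\|h\|_{m+2}+\|u\|_{m+1}+\|u'\|_m+\|a\|_{m+2}
\]
is bounded for every $m\geq N$, since the solution can then be continued past $T_*$. Let $m>N$, assume that $Z_{m-1}$ is bounded, and allow constants to depend on this bound. Define $\W_m$ and $\A_m$ with $m$ in place of $N$, and put
\[
U_m=1+\W_m+\A_m+\|\Box h-2u'\|_m^2 .
\]
The elliptic estimate for $\Box$ gives $U_m\sim1+Z_m^2$.

The tensors $h$, $\n h$, $\n^2h$, $u$, $\n u$, $u'$, $\n a$ and $\n^2a$ are bounded in $L^\infty$. The Moser estimates therefore show that $Q$, $a'+a$, $b'+b$ and $(\Box h-2u')'$ are $O_m(Z_m)$. They also show that $[\n^j,\Box]u=O_0(Z_m)$ for $j\leq m$. The computations in Proposition \ref{prop-energy} now give $U_m'\leq CU_m$. Gr\"onwall's inequality completes the induction.
\end{proof}

\begin{remark}\label{rk-rough}
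Suppose a solution of the constraints has small size $\vep$ but is not in $H^\infty$. Approximate $(g_0-\ga,\,u_0^\circ,\,\tr_{g_0}u_0)$ in $H^{N+2}\times H^{N+1}\times H^{N+2}$ by tensors in $C_c^\infty$, and apply Lemma \ref{lem-data}. This gives data sets converging to the given data.

In the stable cases, their developments obey uniform bounds and uniform decay estimates. By \eqref{wave}, $u''$ is also bounded in $H^{N-1}$. Since $N>\frac n2$, a subsequence converges locally in $C^2$ to a global vacuum solution with the given data. The estimates pass to the limit by lower semicontinuity, where we apply them to $\|g(t)-g(t')\|_{N+2}$ to obtain $g_\infty$. As $N+2>\frac n2+2$, the classical geometric uniqueness theorem \cite{CB} applies to this solution. So the stability statements cover the full class of data in \cite{Wang}.
\end{remark}

\end{document}
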